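\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbf{R}} \def\C{\mathbf{C}} \def\Z{\mathbf{Z}} \def\HH{\mathbf{H}}
\def\CA{\mathcal{A}} \def\CB{\mathcal{B}} \def\CF{\mathcal{F}} \def\CG{\mathcal{G}}
\def\CH{\mathcal{H}} \def\CI{\mathcal{I}} \def\CP{\mathcal{P}} \def\CQ{\mathcal{Q}}
\def\CR{\mathcal{R}} \def\DD{\mathfrak{D}} \def\e{\mathbf{e}} \def\f{\mathbf{f}}
\def\val{\operatorname{val}}
\renewcommand{\Re}{\operatorname{Re}} \renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{A convergent Dyson series for non-renormalisable interactions}
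\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The renormalised perturbation series of a local polynomial interaction of bosons is generally expected to diverge. We show that it can converge when the interaction is sufficiently non-renormalisable. Consider the generalised free field with covariance $|x|^{-\alpha}$ on $\R^d$, for an irrational $\alpha>\max\{2,4d-4\}$. At bounded momenta, the absolute values of all analytically renormalised connected diagrams with $N$ vertices add up to at most $C^N$ if and only if $\alpha$ is a Brjuno number. No ultraviolet or infrared cutoff is used. It follows that, for almost every such $\alpha$ and every real polynomial interaction, the Dyson series converges in norm at small coupling, on states of bounded mass, to a unitary and Poincar\'e invariant scattering operator. This holds in every space-time dimension, including four.
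\end{abstract}

\tableofcontents

\section{Introduction}

The theorem of Bogoliubov, Parasiuk, Hepp and Zimmermann \cite{BP,Hepp,Zim} gives a finite value to every Feynman diagram. In Hairer's formulation \cite{Hairer} it applies to kernels with singularities of any order, whether or not they come from a renormalisable theory, but it treats one diagram at a time. The quantities one is really after are sums over all diagrams, and the number of diagrams with $N$ vertices grows factorially. The purpose of this article is to prove that such sums can nevertheless converge. Theorem~\ref{theo:main} bounds the total contribution of order $N$ by $C^N$ for the kernel $|x|^{-\alpha}$, for almost every sufficiently large $\alpha$, and it identifies the exceptional irrational exponents exactly. Theorem~\ref{theo:S} deduces that the perturbative scattering operator sums to an exactly unitary operator at low energies.

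This runs against an expectation going back to Dyson \cite{Dyson}: a series with a positive radius of convergence would also make sense for the sign of the coupling that makes the vacuum unstable. Following early work of Hurst and Thirring \cite{Hurst,Thirring}, divergence was proved for polynomial interactions in two dimensions by Jaffe \cite{Jaffe} and for $\Phi^4_3$ by de Calan and Rivasseau \cite{dCR82}. The upper bounds of \cite{dCR81,FMRS} for $\Phi^4_4$ are factorial, and it has been argued that factorial growth is also a general feature of effective theories \cite{Zhit}. The familiar mechanisms that remove this growth are fermionic cancellations \cite{GK}, trigonometric interactions \cite{FS}, a restriction to planar diagrams \cite{tHooft}, or a cutoff on the total energy \cite{BFS}. None of them is present here. The closest precedent we know of is in the theory of integrable quantum impurities, where Fendley, Lesage and Saleur \cite{FLS} raised the prospect of a controlled perturbation theory for irrelevant operators, defined by analytic continuation. We are not aware of an earlier convergence theorem for a local quartic interaction of bosons without cutoffs.

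The field with covariance $|x|^{-\alpha}$ is a local Wightman field. It is the boundary value of a free massive field on anti-de Sitter space \cite{DR}, where $\alpha$ varies continuously with the mass. The scope of our results should however be stated plainly. They do not cover the canonical free field, for which $\alpha=d-2$, so they say nothing about $\Phi^4_4$. The radius of convergence we obtain also shrinks as the energy grows, so we do not construct an interacting Wightman theory.

The proof takes place in configuration space. Its main ingredient is a replacement for Hepp sectors in which a cluster of $j$ points is given a radius proportional to $j$. We borrow this geometry from Cartan's lemma \cite{Cartan} and from the vortex ball construction of Jerrard and Sandier \cite{Jerrard,Sandier}. It allows all nested subtractions to be performed at once by rotating clusters in the complex domain, in the spirit of the regularisation of twisted cycles \cite{AK}. On the resulting contours the vertices stay a fixed distance apart, and this effective hard core is what removes the factorial. Small divisors are handled by the counting argument of Siegel and Brjuno \cite{Siegel,Brjuno}. Our real time contour, which is Euclidean at short distances, is similar to that of \cite{Witten}.

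Section~\ref{sec:formula} is geometric and derives the contour formula. Section~\ref{sec:main} contains the estimates and the proof that the arithmetic condition is necessary. Section~\ref{sec:S} deals with the scattering operator.

\section{A contour formula for renormalised diagrams}\label{sec:formula}

Fix an integer $d\ge1$. We write points of $\R^d$ as $x=(x^0,\vec x)$, we write $z\cdot w$ for the complex \emph{bilinear} extension of the Euclidean scalar product, and we write $|z|$ for the Hermitian norm on $\C^d$.

\begin{definition}
A \emph{Feynman diagram} $\Gamma$ with $N$ vertices is a multigraph on $V=\{1,\dots,N\}$ without self-loops. We write $m_{ab}$ for the number of edges joining $a$ and $b$, $\val(a)$ for the valence of $a$, and $\Gamma!=\prod_{a<b}m_{ab}!$. For $u\subset V$, let $m(u)$ be the number of edges with both ends in $u$, and set
\[
\deg u=d(|u|-1)-\alpha\, m(u)\;.
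\]
We abbreviate $m(\Gamma)=m(V)$ and $\deg\Gamma=\deg V$. The set of connected diagrams on $V$ is denoted by $\CG_N$.
\end{definition}

Let $X=(\R^d)^N/\R^d$ be the space of configurations modulo translations, with the Lebesgue measure obtained by pinning one vertex. Its dual is $X^*=\{p:\sum_a p_a=0\}$, on which we use the norm $|p|=\sum_a|p_a|$.

In order to treat both signatures together, let $\HH=\{\lambda\ne0:\Re\lambda\ge0\}$ and set
\[
R_\lambda x=(\lambda x^0,\vec x)\;,\qquad K_\lambda(x)=(R_\lambda x\cdot R_\lambda x)^{-\alpha/2}\;,\qquad\lambda\in\HH\;.
\]
We use the principal branch for $\Re\lambda>0$ and extend it by continuity. Thus $K_1=|x|^{-\alpha}$, while $K_i$ and $K_{-i}$ are the time-ordered and anti-time-ordered propagators. For $\Re\alpha<0$, the function
\begin{equation}\label{e:Pi}
(\Pi_\lambda\Gamma)(x)=\prod_{a<b}K_\lambda(x_a-x_b)^{m_{ab}}
\end{equation}
is continuous and polynomially bounded on $X$.

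Recall Bernstein's theorem \cite{Bernstein}: if a real polynomial $P$ is positive on an open set $\Omega$ and vanishes on its boundary, then $s\mapsto P^s\mathbf 1_\Omega$ extends from $\Re s>0$ to a meromorphic function on $\C$ with values in the tempered distributions. We apply it to the sets on which the quadratic forms in \eqref{e:Pi} have prescribed signs. This shows that, for $\lambda\in\{1,\pm i\}$, the distribution $\Pi_\lambda\Gamma$ extends meromorphically to all $\alpha\in\C$. We will see that its poles are rational.

\begin{definition}
For irrational $\alpha$, the \emph{renormalised amplitude} of $\Gamma$ is the Fourier transform $\hat\Gamma_\lambda(p)=\int_Xe^{ip\cdot x}(\Pi_\lambda\Gamma)(x)\,dx$. It is a distribution on $X^*$, homogeneous of degree $-\deg\Gamma$.
\end{definition}

\begin{remark}
This is analytic renormalisation \cite{Speer,NST}. It is canonical here: renormalisation procedures differ by derivatives of delta functions, whose degrees are integers, so for irrational $\alpha$ no other procedure respects scaling. In the language of \cite{Hairer} our diagrams carry one leg at each vertex, and deleting a leg amounts to setting its momentum to zero.
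\end{remark}

The basic example is the Fourier transform of a power \cite{GS}. Writing $\mathsf G$ for Euler's Gamma function, one has
\begin{equation}\label{e:beta}
\int_{\R^d} e^{ip\cdot x}|x|^{-\omega-d}\,dx=\beta(\omega)|p|^\omega\;,\qquad
\beta(\omega)=\pi^{d/2}\,2^{-\omega}\,\frac{\mathsf G(-\omega/2)}{\mathsf G((\omega+d)/2)}\;.
\end{equation}
It displays two competing effects. The coefficient $\beta(\omega)$ is typically factorially \emph{small} when the order of divergence $\omega$ is large, but it blows up when $\omega$ approaches an even integer. This suggests the following question.

\medskip\noindent\textbf{Main question:} Can the growing order of divergence of large diagrams compensate for their number?\medskip

A diagram with $N$ vertices may require about $N$ nested subtractions, each of order about $N$. A geometric constant lost at each of them would therefore be raised to a power of order $N^2$. For this reason we need a decomposition of $X$ that loses no constant at all.

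\subsection{Growing balls}

Let $x\in X$ be a configuration of distinct points. For non-empty $u\subset V$ and $\ell>0$, let $\bar x_u$ be the barycentre of $\{x_a\}_{a\in u}$ and let $\CB_u(\ell)$ be the closed ball with centre $\bar x_u$ and radius $|u|\ell$. For disjoint $u$ and $v$ one has $|\bar x_{u\cup v}-\bar x_u|=|v|\,|\bar x_u-\bar x_v|/(|u|+|v|)$, so that
\begin{equation}\label{e:merge}
\CB_u(\ell)\cap\CB_v(\ell)\ne\emptyset\quad\Rightarrow\quad\CB_u(\ell)\cup\CB_v(\ell)\subset\CB_{u\cup v}(\ell)\;.
\end{equation}
In a partition of $V$, an \emph{$\ell$-merger} replaces two blocks whose balls meet by their union. Starting from the singletons and performing $\ell$-mergers as long as possible, we reach a partition $\CP_\ell$ with disjoint balls. It does not depend on the order of the mergers. Indeed, by \eqref{e:merge}, two different mergers can be completed to a common partition by one further merger each, and one concludes by induction on the number of blocks. The partition $\CP_\ell$ consists of singletons for small $\ell$, becomes coarser as $\ell$ increases, and is right-continuous in $\ell$.

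A \emph{forest} is a collection $\CF$ of non-empty subsets of $V$ which contains all singletons and any two elements of which are nested or disjoint. We use the words root, parent and child with respect to inclusion, we write $u^+$ for the parent of $u$, and we write $\CF_\circ$ for the elements that are not singletons. To a configuration $x$ we associate the forest $\CF(x)=\bigcup_{\ell\le1}\CP_\ell$.

Any forest provides linear coordinates on $X$, namely
\[
y=(\bar x_v)_{v\text{ root}}\quad\text{modulo translations}\;,\qquad
y^u=(\bar x_v-\bar x_u)_{v\text{ child of }u}\quad(u\in\CF_\circ)\;.
\]
We view each $y^u$ as a configuration of the children modulo translations. This change of variables then preserves Lebesgue measure, since it repeatedly replaces a family of points by a weighted mean and by differences. For any family of points indexed by disjoint sets, put
\[
\rho(y)=\min_{v\ne w}\frac{|y_v-y_w|}{|v|+|w|}\;,
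\]
with $\min\emptyset=\infty$. Let $\Sigma_\star$ be the set of configurations of the roots with $\rho>1$. Let $\Sigma_u$ be the set of values of $y^u$ for which $\rho=1$ and the children of $u$ can be assembled into $u$ by $1$-mergers. By \eqref{e:merge}, every $\sigma\in\Sigma_u$ satisfies
\begin{equation}\label{e:sigma}
|\sigma_v|\le|u|-|v|\;,\qquad|\sigma_v-\sigma_w|\ge|v|+|w|\quad(v\ne w)\;.
\end{equation}

\begin{lemma}\label{lem:cell}
One has $\CF(x)=\CF$ if and only if $y\in\Sigma_\star$ and, for every $u\in\CF_\circ$, one has $y^u=\ell_u\sigma^u$ with $\sigma^u\in\Sigma_u$. Here $0<\ell_u\le1$ if $u$ is a root and $0<\ell_u<\ell_{u^+}$ otherwise.
\end{lemma}

\begin{proof}
If $\CF(x)=\CF$, let $\ell_u$ be the first time at which $u$ is a block. The balls of its children are disjoint just before that time and merge into $u$ at that time, which gives the stated conditions.

Conversely, assume these conditions and set $\ell_u=0$ for singletons. For $\ell\le1$, let $\CQ_\ell$ consist of the maximal $u\in\CF$ with $\ell_u\le\ell$. This partition can be reached by $\ell$-mergers, so it suffices to show that its balls are disjoint. Take distinct $v,w\in\CQ_\ell$, let $v'\supset v$ and $w'\supset w$ be their largest disjoint ancestors, and set $\ell'=\max\{\ell,\ell_{v'},\ell_{w'}\}$. Repeated use of \eqref{e:merge} gives $\CB_v(\ell)\subset\CB_{v'}(\ell')$ and $\CB_w(\ell)\subset\CB_{w'}(\ell')$. If $v'$ and $w'$ are children of some $u$, then $\ell'<\ell_u=\rho(y^u)$. Otherwise they are roots and $\ell'\le1<\rho(y)$. In both cases the two larger balls are disjoint.
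\end{proof}

In the variables $t_u=\ell_u/\ell_{u^+}$, with $t_u=\ell_u$ for roots, each of these cells is therefore a product. If $u$ has $c$ children, define a finite measure $\nu_u$ on $\Sigma_u$ by $dy^u=\ell_u^{d(c-1)-1}d\ell_u\,\nu_u(d\sigma^u)$. We then have
\begin{equation}\label{e:dx}
\ell_u=\prod_{w\supseteq u}t_w\;,\qquad dx=dy\prod_{u\in\CF_\circ}t_u^{d(|u|-1)-1}\,dt_u\,\nu_u(d\sigma^u)\;.
\end{equation}

\subsection{Complex configurations}

We now deform the cells in two ways. The first is to let each $t_u$ range over the closed unit disc. The second is a Wick rotation which leaves the clusters untouched. For $y\in\Sigma_\star$, call \emph{gaps} the bounded components of the complement of $\bigcup_v[y_v^0-|v|,y_v^0+|v|]$ in $\R$. Let $r(y)$ be their number, let $G_v$ be the total length of the gaps to the left of $y_v^0$, and set
\[
y_v^\lambda=\bigl(y_v^0+(\lambda-1)G_v,\ \vec y_v\bigr)\;.
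\]
The numbers $y_v^0-G_v$ all lie in an interval of length $2N$. For real $\lambda>0$, the map $y\mapsto y^\lambda$ stretches each gap by the factor $\lambda$, so it is a bijection of $\Sigma_\star$ with Jacobian $\lambda^{r(y)}$.

For $\lambda\in\HH$ and $|t_u|\le1$, define $\ell_u$ by \eqref{e:dx} and set
\begin{equation}\label{e:z}
z_a=y^\lambda_{(a)}+\sum_{u\in\CF_\circ,\;u\ni a}\ell_u\,\sigma^u_{(a)}\ \in\C^d\;,
\end{equation}
where the subscript $(a)$ selects the root, or the child of $u$, that contains $a$. For $a\ne b$, let $a\wedge b$ be the smallest element of $\CF$ containing both. If there is none, we set $a\wedge b=\star$ and $\ell_\star=1$, and we regard the roots as the children of $\star$. Then
\[
z_a-z_b=\ell_{a\wedge b}\,\zeta_{ab}\;,
\]
where $\zeta_{ab}$ is a polynomial in $t$ and $\lambda$. The point of the construction is that $\zeta_{ab}$ stays away from the complex light cone. Let $L$ be the norm on $\C^d$ whose unit ball is the convex hull of $\{e^{i\theta}x:x\in\R^d,\ |x|\le1\}$, and note that $L(z)\ge|z|$.

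\begin{lemma}\label{lem:cone}
For $a\ne b$ one has $|\zeta_{ab}\cdot\zeta_{ab}|\ge2|\zeta_{ab}|\ge4$. If $|t_w|=1$ for all $w$, then for $u,v\in\CF$ one also has
\begin{equation}\label{e:L}
L(\bar z_v-\bar z_u)\le|u|-|v|\quad(v\subset u)\;,\qquad L(z_b-\bar z_u)\ge|u|+1\quad(b\notin u)\;.
\end{equation}
\end{lemma}

\begin{proof}
Let $v\ni a$ and $w\ni b$ be children of $a\wedge b$ and put $J=|v|+|w|$. Summing \eqref{e:sigma} along the two branches gives $\zeta_{ab}=D+h$ with $L(h)\le J-2$, where $D$ is either $\sigma_v-\sigma_w$ or $y_v^\lambda-y_w^\lambda$. There is a real unit vector $\e$ such that
\begin{equation}\label{e:D}
\Re(\e\cdot D)\ge J\quad\text{and}\quad D-(\e\cdot D)\e\ \text{ is real}\;.
\end{equation}
Indeed, if $v$ and $w$ are roots separated by a gap, one takes $\e=\pm(1,\vec0)$. In all other cases $D$ is real with $|D|\ge J$, and one takes $\e=D/|D|$.

Let $n\in\C^d$ satisfy $n\cdot n=0$. We claim that there is a linear form $\eta$ with
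\[
\eta(n)=0\;,\qquad|\eta|\le L\;,\qquad|\eta(D)|\ge J\;.
\]
For any real $\f\perp\e$ with $|\f|\le1$, the form $\eta(z)=(\e+i\f)\cdot z$ has the last two properties. If $n\neq0$, multiply $n$ by a phase so that $\e\cdot n$ is real, and write $n=n_1+in_2$. Then $|n_1|=|n_2|$, and $n_2$ is orthogonal to $n_1$ and to $\e$. The choice $\f=(\e\cdot n_1)n_2/|n_2|^2$ gives $\eta(n)=0$, which proves the claim. Consequently
\[
L(\zeta_{ab}-n)\ge|\eta(D+h)|\ge2
\]
for every null vector $n$. In particular $\zeta_{ab}\ne0$, so we can write $\zeta_{ab}=e^{i\theta}(x_1+ix_2)$ with real orthogonal vectors such that $x_1\neq0$ and $|x_1|\ge|x_2|$. Taking $n=e^{i\theta}(|x_2|x_1/|x_1|+ix_2)$ yields $|x_1|-|x_2|\ge2$. Hence $|\zeta_{ab}\cdot\zeta_{ab}|=|x_1|^2-|x_2|^2\ge2|\zeta_{ab}|\ge4$.

The first bound in \eqref{e:L} follows by summing \eqref{e:sigma}. For the second, pick $a\in u$ and let $v,w,D$ be as at the start of the proof. Up to a phase, $\bar z_u-z_b$ equals $D+h'$ with $L(h')\le(|v|-|u|)+(|w|-1)$, while $L(D)\ge J$ by \eqref{e:D}.
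\end{proof}

\subsection{The formula}

For a function $h(t)=\sum_{k\ge0} h_kt^k$ holomorphic near the closed unit disc, set
\[
\CI_sh=\sum_{k\ge0}\frac{h_k}{s+k}\;.
\]
This equals $\int_0^1t^{s-1}h(t)\,dt$ when $\Re s>0$. We call a test function \emph{band-limited} if it has the form $\varphi(x)=\int e^{ip\cdot x}f(p)\,dp$ with $f\in C_c^\infty(X^*)$. Such functions are entire and invariant under complex translations. Given one of them, we set
\begin{equation}\label{e:H}
H(t)=\varphi(R_\lambda^{-1}z)\prod_{a<b}(\zeta_{ab}\cdot\zeta_{ab})^{-\alpha m_{ab}/2}\;.
\end{equation}
By Lemma~\ref{lem:cone}, the powers are unambiguously defined by continuation from $(t,\lambda)=(0,1)$, and $H$ is holomorphic near the closed unit polydisc.

\begin{proposition}\label{prop:formula}
Let $\lambda\in\{1,\pm i\}$ and $\alpha\notin\mathbf Q$. Then $\Pi_\lambda\Gamma$ has no pole at $\alpha$ and, for band-limited $\varphi$,
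\begin{equation}\label{e:formula}
(\Pi_\lambda\Gamma)(\varphi)=\sum_\CF\int\lambda^{r(y)+1-N}\Bigl(\bigotimes_{u\in\CF_\circ}\CI_{\deg u}\Bigr)H\;dy\prod_{u\in\CF_\circ}\nu_u(d\sigma^u)\;,
\end{equation}
where the integral runs over $\Sigma_\star\times\prod_u\Sigma_u$.
\end{proposition}

\begin{proof}
We first check that the right hand side makes sense for all $\lambda\in\HH$. Up to a common translation, $R_\lambda^{-1}z_a-y_{(a)}$ is bounded, so the first factor of $H$ decays rapidly in $y$. The remaining factors grow at most polynomially. (The arguments of the $\zeta_{ab}\cdot\zeta_{ab}$ are bounded, since along the segment from $(0,1)$ to $(t,\lambda)$ these are non-vanishing polynomials of bounded degree.) By the Cauchy--Schwarz inequality and Parseval's identity, the tensor product in \eqref{e:formula} is bounded by a multiple of $\sup|H|$. All of these bounds are locally uniform in $\lambda$ and $\alpha$, as long as no $\deg u$ is a non-positive integer. The right hand side is therefore meromorphic in $\alpha$ with rational poles. In $\lambda$, it is continuous on $\HH$ and holomorphic in the interior.

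Now let $\Re\alpha<0$ and $\lambda>0$. The left hand side equals
\[
\lambda^{1-N}\int_X(\Pi_1\Gamma)(x)\,\varphi(R_\lambda^{-1}x)\,dx\;.
\]
We split $X$ into the cells of Lemma~\ref{lem:cell}, use \eqref{e:dx}, and substitute $y^\lambda$ for $y$. Since $\prod_{a<b}\ell_{a\wedge b}^{m_{ab}}=\prod_ut_u^{m(u)}$, this gives \eqref{e:formula}. The identity extends to $\lambda\in\HH$ by analyticity and continuity, and then to all $\alpha$ by analytic continuation. Band-limited functions are dense in the Schwartz space, so there is no pole at irrational $\alpha$.
\end{proof}

\section{The main theorem and its proof}\label{sec:main}

Let $1=q_0\le q_1<q_2<\dots$ be the denominators of the continued fraction of an irrational real number $\alpha$. It is called a \emph{Brjuno number} if
\[
\sum_{k\ge0}\frac{\log q_{k+1}}{q_k}<\infty\;.
\]
Almost every real number has this property. We set $\alpha_d=\max\{2,4d-4\}$.

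\begin{theorem}\label{theo:main}
Let $\alpha>\alpha_d$ be irrational. The amplitudes $\hat\Gamma_1$ and $\hat\Gamma_{\pm i}$ of every connected diagram are continuous functions. Write
\[
\|\Gamma\|=\max_{\lambda\in\{1,\pm i\}}\ \sup_{|p|\le1}|\hat\Gamma_\lambda(p)|\;.
\]
If $\alpha$ is a Brjuno number, then for every $B>0$ there exists $C$ such that
\begin{equation}\label{e:main}
\frac1{N!}\sum_{\Gamma\in\CG_N}\frac{B^{m(\Gamma)}}{\Gamma!}\,\|\Gamma\|\le C^N\qquad\text{for all }N\ge1\;.
\end{equation}
If $\alpha$ is not a Brjuno number, then \eqref{e:main} fails for all $B,C>0$, even when the sum is restricted to diagrams whose valences are at most six.
\end{theorem}

The weights in \eqref{e:main} are the usual symmetry factors. Indeed, let $U,O_1,\dots,O_k$ be polynomials. By Wick's theorem, the connected correlation function of the fields ${:}O_a(\phi){:}$ for the interaction $g\,{:}U(\phi){:}$ has the expansion
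\begin{equation}\label{e:series}
\sum_{n\ge0}\frac{(-\lambda g)^n}{n!}\sum_{\Gamma\in\CG_{k+n}}\frac{1}{\Gamma!}\prod_{a\le k}O_a^{(\val a)}(0)\prod_{a>k}U^{(\val a)}(0)\;\hat\Gamma_\lambda(p_1,\dots,p_k,0,\dots,0)\;.
\end{equation}
Here $\lambda=1$ gives the Schwinger functions and $\lambda=i$ the time-ordered functions.

\begin{corollary}
Let $\alpha>\alpha_d$ be a Brjuno number. For every $E>0$ there is $g_0>0$ such that \eqref{e:series} converges absolutely and uniformly for $|p|\le E$ and complex $|g|\le g_0$.
\end{corollary}

\begin{proof}
We may assume that $E\ge1$. By homogeneity, $|\hat\Gamma_\lambda(p)|\le E^{\alpha m(\Gamma)}\|\Gamma\|$ for $|p|\le E$. It remains to use \eqref{e:main} and $(n+k)!\le 2^{n+k}\,n!\,k!$.
\end{proof}

For $U=\phi^4$, the $n$th term of \eqref{e:series} is homogeneous of degree $n(2\alpha-d)$ plus a constant. The series thus converges for \emph{every} $g$ when the momenta are small enough.

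In the next three subsections we prove the continuity statement and \eqref{e:main}. Since $\Pi_{-i}\Gamma$ is the complex conjugate of $\Pi_i\Gamma$, we only consider $\lambda\in\{1,i\}$. Constants called $C$ may change from line to line, but they never depend on $N$, $\Gamma$ or $\CF$.

\subsection{Small divisors}

\begin{lemma}\label{lem:divisors}
For every $\Gamma$ and $\CF$ there is a function $\kappa$ on the torus $(\R/2\pi\Z)^{\CF_\circ}$ such that, for every $H$ of the form \eqref{e:H},
\[
\Bigl(\bigotimes_u\CI_{\deg u}\Bigr)H=\int\kappa(\theta)\,H(e^{i\theta})\,d\theta\;,\qquad|\kappa|\le C^N\,\DD(\Gamma)\;.
\]
Here $\DD(\Gamma)$ is finite, and $\DD(\Gamma)\le C^{N+m(\Gamma)}$ if $\alpha$ is a Brjuno number.
\end{lemma}

\begin{proof}
Write $\deg u=\delta_u-n_u$ with $n_u\in\Z$ and $|\delta_u|=\|\alpha m(u)\|_\Z$, where $\|\cdot\|_\Z$ is the distance to the nearest integer. We split
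\[
\CI_{\deg u}h=\frac{h_{n_u}}{\delta_u}+\sum_{k\ne n_u}\frac{h_k}{k-n_u+\delta_u}\;.
\]
We call the first term resonant. It is absent if $n_u<0$, and in particular if $m(u)=0$. Both terms are averages of $h(e^{i\theta})e^{-in_u\theta}$, against the functions $1/\delta_u$ and $\sum_{k\ne0}e^{-ik\theta}/(k+\delta_u)$ respectively. The latter differs from the sawtooth $i(\theta-\pi)$ by an absolutely convergent series, so it is bounded uniformly over $|\delta_u|\le1/2$.

Expanding the tensor product, we obtain at most $2^N$ terms, indexed by the set $\CR\subset\CF_\circ$ on which the resonant term is chosen. Such a term vanishes if $\CR$ contains two sets $v\subsetneq u$ with $m(v)=m(u)$. Indeed, no edge $\{a,b\}$ then has $v\subsetneq a\wedge b\subseteq u$, so $t_v$ enters \eqref{e:H} only through the product $t_ut_v$. In every monomial of $H$, the exponent of $t_u$ is therefore at least that of $t_v$, whereas $n_u=n_v-d(|u|-|v|)<n_v$. We discard these terms, and we let $\DD(\Gamma)$ be the largest value of $\prod_{u\in\CR}|\delta_u|^{-1}$ over all $\CF$ and all remaining $\CR$.

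To bound this product, recall that $\|n\alpha\|_\Z>1/(2q_k)$ for $0<n<q_k$. Let $\CR_k$ consist of those $u\in\CR$ with $|\delta_u|<1/(4q_k)$, ordered by inclusion. A minimal element of $\CR_k$ contains at least $q_k$ edges. If $u$ has exactly one child $v$ in $\CR_k$, then $n=m(u)-m(v)$ is positive and $\|n\alpha\|_\Z<1/(2q_k)$, so $u$ contains at least $q_k$ edges that are not in $v$. These sets of edges are disjoint. The elements with several children are fewer than the minimal ones, so that $|\CR_k|\le2m(\Gamma)/q_k$. Hence
\[
\prod_{u\in\CR}|\delta_u|^{-1}\le4^N\prod_{k\ge0}(4q_{k+1})^{2m(\Gamma)/q_k}\;,
\]
which is at most $C^{N+m(\Gamma)}$ for a Brjuno number.
\end{proof}

\subsection{The size of the contours}

From now on $t_u=e^{i\theta_u}$. For each forest, \eqref{e:z} then parametrises a contour in complex configuration space, which we endow with the measure
\[
\mu_\CF=dy\prod_{u\in\CF_\circ}\nu_u(d\sigma^u)\,d\theta_u\;.
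\]
Neither the contour nor its measure depends on the diagram. There are factorially many forests, but we now show that the contours are only exponentially large near any given configuration.

Fix a lattice $\Lambda\subset\C^d$ such that every point is within $L$-distance $1/4$ of $\Lambda$. For $\xi\in\Lambda^N$ with $\xi_1=0$, set
\[
Q_\xi=\{z\,:\,L(z_a-z_1-\xi_a)\le1/4\ \text{ for all }a\}\;.
\]
These sets cover the space of all complex configurations.

\begin{lemma}\label{lem:volume}
One has $\mu_\CF(z\in Q_\xi)\le C^N$ for all $\CF$ and $\xi$.
\end{lemma}

\begin{proof}
On $Q_\xi$, each difference $\bar z_v-\bar z_w$ is within distance $1/2$ of a prescribed point. For roots one has $y_v=\Re\bar z_v+\Im\bar z_v$, both for $\lambda=1$ and for $\lambda=i$. This confines $y$ to a set of measure at most $C^N$.

Write $\ell_u=e^{i\vartheta_u}$ and note that $\theta\mapsto\vartheta$ preserves the measure on the torus. For children $v,w$ of $u$, one has $\bar z_v-\bar z_w=e^{i\vartheta_u}(\sigma^u_v-\sigma^u_w)$, so we can treat each $u$ separately. If $u$ has $c$ children, then $\Sigma_u$ is covered by at most $c^2$ pieces, on each of which some difference $D=\sigma_v-\sigma_w$ has length exactly $J=|v|+|w|$. On such a piece, $\nu_u$ is $J$ times the product of the surface measure in $D$ and the Lebesgue measures in the other $c-2$ differences $\sigma_{v'}-\sigma_w$.

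If $(\vartheta,D)$ and $(\vartheta',D')$ are both allowed, then $|e^{i(\vartheta-\vartheta')}D-D'|\le1$. Taking the imaginary part gives $J|\sin(\vartheta-\vartheta')|\le1$, so $\vartheta_u$ is confined to a set of measure $C/J$. Given $\vartheta_u$, each of the $c-1$ differences lies in a real ball of radius $1/2$. The factors $J$ cancel, and $u$ contributes at most $c^2C^c$. The claim follows since the total number of children is at most $2N$.
\end{proof}

\begin{lemma}\label{lem:count}
For every $\xi$, at most $C^N$ forests have a contour that meets $Q_\xi$.
\end{lemma}

\begin{proof}
Let $z\in Q_\xi$ lie on the contour of $\CF$, translated so that $z_1=0$. For each $u\in\CF$, choose $c_u\in\Lambda$ with $L(c_u-\bar z_u)\le1/4$. By \eqref{e:L},
\begin{equation}\label{e:recover}
u=\{a\,:\,L(\xi_a-c_u)\le|u|\}\;,
\end{equation}
so that $u$ is determined by $|u|$ and $c_u$.

Among the children of each $u\in\CF_\circ$, call one of maximal size \emph{heavy} and the others \emph{light}. We list the heavy child first and then the light ones in the order of their least elements. We also list the roots in the order of their least elements. Forgetting the labels, we obtain an ordered forest with at most $2N$ nodes. There are at most $C^N$ of these, so we may fix it, and this fixes all the sizes.

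We now recover $\CF$ from the top down and from left to right, using \eqref{e:recover}. When we come to a root or a light child $v$, its least element $a$ is already known: it is the least element of $V$, respectively of $v^+$, that has not yet been assigned. Since $L(c_v-\xi_a)\le|v|$, there are at most $C|v|^{2d}$ choices for $c_v$. When we come to the heavy child $v$ of $u$, \eqref{e:L} gives $L(c_v-c_u)\le|u|-|v|+1/2$. The number of choices is then at most
\[
C(|u|-|v|)^{2d}\le C\prod_{w}(2|w|)^{2d}\;,
\]
where $w$ runs over the light children of $u$.

It remains to bound products of sizes. The product over the roots is at most $2^N$. A light set has at most half the size of its parent, so light sets with sizes in $[2^k,2^{k+1})$ are disjoint. The product of the sizes of all light sets is therefore at most $\prod_{k\ge0}2^{(k+1)N/2^k}=16^N$.
\end{proof}

\subsection{Proof of the exponential bound}

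For $\xi\in\Lambda$, set
\[
F(\xi)=\sup\bigl\{|w\cdot w|^{-\alpha/2}\,:\,|w-\xi|\le1/2,\ |w\cdot w|\ge2|w|\ge4\bigr\}\;,
\]
with $\sup\emptyset=0$. We claim that $\bar F=\sum_\xi F(\xi)$ is finite. This is the only step of the proof that uses the assumption $\alpha>\alpha_d$.

If $F(\xi)\ge s^{-\alpha/2}$ for some $s\ge4$, then the unit ball around $\xi$ is contained in the set $\{|w|\le Cs,\ |w\cdot w|\le Cs\}$. For $d=1$ this set has volume at most $Cs$. For $d\ge2$, fix the last $d-2$ coordinates, which contribute a factor $Cs^{2d-4}$, and write $w_\pm=w^0\pm iw^1$. For given $w_+$, the variable $w_-$ is confined to a set of area $Cs^2\min\{1,|w_+|^{-2}\}$, and integrating over $|w_+|\le Cs$ gives $Cs^2\log s$. In all cases, there are at most $Cs^{\alpha_d/2}\log s$ such points $\xi$, and summing over dyadic values of $s$ proves the claim.

By Proposition~\ref{prop:formula} and Lemma~\ref{lem:divisors}, $(\Pi_\lambda\Gamma)(\varphi)$ is the integral of $\varphi(R_\lambda^{-1}z)$ against a complex measure on the union of the contours. On a contour one has $|\ell_u|=1$, so Lemma~\ref{lem:cone} shows that $|\zeta_{ab}\cdot\zeta_{ab}|^{-\alpha/2}\le F(\xi_a-\xi_b)$ on $Q_\xi$. It also shows that the points $\xi_a$ are \emph{distinct} whenever $Q_\xi$ meets a contour. By Lemmas~\ref{lem:volume} and~\ref{lem:count}, the total variation of our measure is thus at most
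\begin{equation}\label{e:mass}
C^N\,\DD(\Gamma)\ {\sum_\xi}'\ \prod_{a<b}F(\xi_a-\xi_b)^{m_{ab}}\;,
\end{equation}
where the sum runs over families of distinct lattice points with $\xi_1=0$. For connected $\Gamma$ this is finite, as one sees by summing along a spanning tree.

On the contours, the imaginary part of $R_\lambda^{-1}(z_a-z_b)$ is bounded by $4N$, so that $|e^{ip\cdot R_\lambda^{-1}z}|\le e^{4N|p|}$. By Fubini's theorem, $\hat\Gamma_\lambda(p)$ is the integral of $e^{ip\cdot R_\lambda^{-1}z}$ against the same measure. It is therefore continuous, and $\|\Gamma\|$ is bounded by $e^{4N}$ times \eqref{e:mass}.

Assume now that $\alpha$ is a Brjuno number. We can then absorb $\DD(\Gamma)$ into $C^NB^{m(\Gamma)}$ by increasing $B$ and $C$. Write $F_{ab}=F(\xi_a-\xi_b)$. Every connected diagram contains a spanning tree $T$, and $\sum_{m\ge1}x^m/m!\le xe^x$ for $x\ge0$. Hence
\[
\sum_{\Gamma\in\CG_N}\ \prod_{a<b}\frac{(BF_{ab})^{m_{ab}}}{m_{ab}!}\le\exp\Bigl(B\sum_{a<b}F_{ab}\Bigr)\sum_T\prod_{\{a,b\}\in T}BF_{ab}\;.
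\]
Since the $\xi_a$ are distinct, the exponential is at most $e^{B\bar FN}$. Summing each tree over $\xi$ and using Cayley's formula, we find that the left hand side of \eqref{e:main} is at most
\[
C^N\,e^{B\bar FN}\,(B\bar F)^{N-1}\,\frac{N^{N-2}}{N!}\;.
\]
Since $N^N\le e^NN!$, this proves \eqref{e:main}.

\subsection{Necessity of the Brjuno condition}

We use diagrams whose Euclidean amplitudes can be computed. For a connected diagram with two terminals $1$ and $2$, homogeneity and invariance under $O(d)$ give
\[
\hat\Gamma_1(p,-p,0,\dots,0)=\CA(\Gamma)\,|p|^\omega\;,\qquad\omega=-\deg\Gamma\;,
\]
for some constant $\CA(\Gamma)$. A single edge has $\CA=\beta(\alpha-d)\ne0$. When two diagrams are joined in series, their distributions are tensorised, so their constants multiply.

If $\Gamma'$ is obtained from $\Gamma$ by joining the terminals with a double edge, then
\begin{equation}\label{e:parallel}
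\CA(\Gamma')=\CA(\Gamma)\,\beta(\omega+2\alpha)/\beta(\omega)\;.
\end{equation}
To see this, pin $x_2=0$ and use the test function $\psi(x_1)\chi(\varepsilon x_3,\dots,\varepsilon x_N)$, where $\psi\in C_c^\infty(\R^d\setminus\{0\})$ and $\chi\in C_c^\infty$ with $\chi(0)=1$. By \eqref{e:beta} and dominated convergence in Fourier space, its pairing with $\Pi_1\Gamma$ tends to $\CA(\Gamma)\beta(\omega)^{-1}\int|x|^{-\omega-d}\psi(x)\,dx$ as $\varepsilon\to0$. The same applies to $\Gamma'$. Away from $x_1=0$, one has $\Pi_1\Gamma'=|x_1|^{-2\alpha}\,\Pi_1\Gamma$ by analytic continuation, and \eqref{e:parallel} follows.

Suppose that $\Gamma'$ has $2q_k$ edges and an odd number of vertices, so that $(\omega+2\alpha)/2\equiv\alpha q_k$ modulo $1$. Recall that $\|\alpha q_k\|_\Z\le1/q_{k+1}$. The reflection formula and Stirling's formula then yield, for large $k$,
\begin{equation}\label{e:gain}
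\Bigl|\frac{\beta(\omega+2\alpha)}{\beta(\omega)}\Bigr|\ge\frac{1}{Cq_k^{2\alpha}}\,\frac{|\sin\pi\alpha(q_k-1)|}{|\sin\pi\alpha q_k|}\ge\frac{q_{k+1}}{Cq_k^{2\alpha}}\;.
\end{equation}

Assume now that $\alpha$ is not a Brjuno number. Let $k_1<k_2<\dots$ be the sufficiently large indices with $q_{k+1}\ge q_k^{8\alpha}$. For these, \eqref{e:gain} is at least $q_{k+1}^{1/2}$. Set
\[
Q_j=q_{k_j}\;,\qquad b_j=\frac{\log q_{k_j+1}}{2Q_j}\;.
\]
Then $Q_{j+1}\ge Q_j^2$. Moreover $\sum_jb_j=\infty$, since $\sum_k(\log q_k)/q_k$ is always finite.

Let $\Gamma_1$ be a path of $2Q_1-2$ edges whose ends are joined by a double edge. Given $\Gamma_j$, put $n_j=\lfloor(Q_{j+1}-2)/Q_j\rfloor$. Join in series $n_j$ copies of $\Gamma_j$ and $2(Q_{j+1}-1-n_jQ_j)$ single edges, with a single edge at each end, and then join the two ends by a double edge. This defines $\Gamma_{j+1}$. The number of single edges used lies between $2$ and $2Q_j$. By induction, $\Gamma_j$ has $2Q_j$ edges, an odd number of vertices, terminals of valence three, and all valences at most six.

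By \eqref{e:parallel} and \eqref{e:gain}, the numbers $a_j=Q_j^{-1}\log|\CA(\Gamma_j)|$ satisfy
\[
a_{j+1}\ge\tau_j\,a_j-\frac{C}{Q_j}+b_{j+1}\;,\qquad\tau_j=\frac{n_jQ_j}{Q_{j+1}}\in\Bigl[1-\frac2{Q_j},1\Bigr]\;.
\]
Since $\sum_j1/Q_j<\infty$, the product of the $\tau_j$ is positive and $a_j\to\infty$.

Finally, $\Gamma_j$ has $N\le2Q_j$ vertices and at most $N6^N$ automorphisms, so it occurs in $\CG_N$ with at least $N!/(N6^N)$ labellings. We also have $\Gamma_j!\le4^{Q_j}$ and $\|\Gamma_j\|\ge4^{-\alpha Q_j}|\CA(\Gamma_j)|$. For this $N$, the left hand side of \eqref{e:main} is therefore at least $e^{(a_j-C)Q_j}$, which exceeds any exponential in $N$ as $j\to\infty$. This concludes the proof of Theorem~\ref{theo:main}.\qed

\section{The scattering operator}\label{sec:S}

We now turn to the series that Dyson had in mind. The two-point function of our field on Minkowski space is
\[
W(x)=\bigl(|\vec x|^2-(x^0-i0)^2\bigr)^{-\alpha/2}=\int e^{-ik\cdot x}\varrho(k)\,dk\;.
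\]
We use the following classical facts \cite{GS,DR}. The distribution $\varrho$ is tempered, entire in $\alpha$, and supported in the cone $k^0\ge|\vec k|$. For real $\alpha>d$ it is the continuous function
\[
\varrho(k)=c_\alpha\bigl((k^0)^2-|\vec k|^2\bigr)^{(\alpha-d)/2}\,\mathbf 1_{k^0>|\vec k|}\;,\qquad c_\alpha>0\;.
\]
Let $\alpha>\alpha_d$ be a Brjuno number. In particular $\alpha>d+1$, so that $\varrho(k)/k^0$ is locally bounded. Write $\varrho(dk)=\varrho(k)\,dk$. On the symmetric Fock space $\CH$ over $L^2(\varrho)$, the field is
\[
\phi(x)=\int\bigl(\mathsf a^*(k)e^{ik\cdot x}+\mathsf a(k)e^{-ik\cdot x}\bigr)\,\varrho(dk)\;.
\]
Let $P$ be the total energy-momentum, and let $\CH_E\subset\CH$ be the spectral subspace on which $(P^0)^2-|\vec P|^2<E^2$. This subspace is Poincar\'e invariant, and it contains states with arbitrarily many quanta.

Fix a real polynomial $U$ with $U(0)=0$. The Dyson series is $S(g)=\sum_Ng^NS_N$, where $S_0=1$ and $S_N$ is $(-i)^N/N!$ times the integral over all of space-time of the time-ordered product of $N$ factors ${:}U(\phi){:}$. By Wick's theorem, its renormalised form is
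\begin{equation}\label{e:SN}
S_N=\frac{(-i)^N}{N!}\sum_{\Gamma,j,j'}\frac1{\Gamma!}\prod_{a\in V}\frac{U^{(\val a+j_a+j'_a)}(0)}{j_a!\,j'_a!}\;O(\Gamma,j,j')\;.
\end{equation}
Here $\Gamma$ is a diagram on $V$, not necessarily connected, and the vertex $a$ carries $j_a$ outgoing and $j'_a$ incoming legs. The outgoing legs have momenta $k=(k_1,k_2,\dots)$, the incoming legs have momenta $l=(l_1,l_2,\dots)$, and $p_a$ is the outgoing minus the incoming momentum at $a$. Writing $\mathsf a(l)=\mathsf a(l_1)\mathsf a(l_2)\cdots$, and similarly for $\mathsf a^*(k)$, we set
\[
O(\Gamma,j,j')=\int w(k,l)\,\mathsf a^*(k)\,\mathsf a(l)\,\varrho(dk)\varrho(dl)\;,\qquad
w=\prod_\gamma(2\pi)^d\,\delta\Bigl(\sum_{a\in\gamma}p_a\Bigr)\hat\gamma_i(p)\;,
\]
where $\gamma$ runs over the connected components of $\Gamma$.

Call a component \emph{admissible} if it has both incoming and outgoing legs. By positivity of the energy, any other component is evaluated at zero momenta, where either $\varrho$ or $\hat\gamma_i$ vanishes. Accordingly, we define $S_N$ by \eqref{e:SN} with the sum restricted to terms all of whose components are admissible.

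\begin{theorem}\label{theo:S}
For every $E>0$ there is $g_0>0$ such that the Dyson series converges in operator norm on $\CH_E$ for all complex $|g|\le g_0$. Its sum $S(g)$ commutes with the Poincar\'e group and is unitary for real $g$.
\end{theorem}

For $U=\phi^4$, the operator $S_1$ contains non-zero terms taking two quanta to two and one quantum to three. For small $g\ne0$ of either sign, $S(g)$ thus describes non-trivial scattering and production.

The proof relies on two lemmas. The first is an energy bound of the kind used in \cite{BFS}.

\begin{lemma}\label{lem:energy}
On the subspace $\{P^0\le E\}$, each operator appearing in \eqref{e:SN} with a non-zero coefficient satisfies $\|O(\Gamma,j,j')\|\le C^N\prod_\gamma\|\gamma\|$, where $C$ may depend on $E$ and $U$.
\end{lemma}

\begin{proof}
The operator conserves energy, so we can restrict $w$ to $\sum k^0=\sum l^0\le E$. On this set $|p|\le3E$. For $\Psi$ and $\Phi$ of energy at most $E$, the Cauchy--Schwarz inequality bounds $|\langle\Psi,O\Phi\rangle|^2$ by
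\[
\int|w|\,\frac{\prod k^0}{\prod l^0}\,\|\mathsf a(k)\Psi\|^2\,\varrho(dk)\varrho(dl)\ \cdot\int|w|\,\frac{\prod l^0}{\prod k^0}\,\|\mathsf a(l)\Phi\|^2\,\varrho(dk)\varrho(dl)\;.
\]
In the first factor we integrate over $l$, using one incoming leg of each component to remove its delta function. The function $\varrho(l)/l^0$ is bounded with compact support on $\{l^0\le E\}$, and the numbers of legs and edges are at most $CN$. The result is therefore at most $C^N\prod_\gamma\|\gamma\|$. If there are $n$ outgoing legs, the remaining integral satisfies
\[
\int k_1^0\cdots k_n^0\,\|\mathsf a(k)\Psi\|^2\,\varrho(dk)\le\langle\Psi,(P^0)^n\Psi\rangle\le E^n\|\Psi\|^2\;.
\]
The second factor is bounded in the same way.
\end{proof}

The second lemma is the cutting identity, which we obtain from Veltman's largest time equation \cite{Veltman}. Let $\Gamma$ be connected and let $A\subset V$. Cutting the edges between $A$ and $A^c$ breaks $\Gamma$ into connected \emph{pieces} $\gamma$. Give each cut edge $e$ a momentum $k_e$, and define $p'$ from $p$ by subtracting $k_e$ at the end of $e$ in $A$ and adding it at the other end. We define $\hat\Gamma^A$ by
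\begin{equation}\label{e:cut}
(2\pi)^d\delta\Bigl(\sum_ap_a\Bigr)\hat\Gamma^A(p)=\int\prod_\gamma(2\pi)^d\delta\Bigl(\sum_{a\in\gamma}p'_a\Bigr)\hat\gamma_{\mp i}(p')\prod_e\varrho(dk_e)\;,
\end{equation}
with the upper sign for pieces in $A$. To evaluate it, one solves the delta functions along a tree of cut edges connecting the pieces. The remaining integrand is continuous. Its support is compact, locally uniformly in $p$, because the $k_e$ lie in the forward cone and add up to $\sum_{a\in A}p_a$. Hence $\hat\Gamma^A$ is a continuous function on $X^*$.

\begin{lemma}\label{lem:cut}
One has $\sum_{A\subset V}(-1)^{|A|}\hat\Gamma^A(p)=0$ for every $p\in X^*$.
\end{lemma}

\begin{proof}
The same support property shows that the right hand side of \eqref{e:cut}, paired with a test function in $C_c^\infty$, makes sense as a convolution of distributions for general $\alpha$, and that it is meromorphic in $\alpha$. It therefore suffices to prove the identity in the sense of distributions for $\Re\alpha<0$.

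In that range all kernels are continuous and polynomially bounded. The expression \eqref{e:cut} is then the Fourier transform of a product over the edges, with a factor $K_{-i}$ for edges inside $A$, a factor $K_i$ for edges inside $A^c$, and a factor $W(x_a-x_b)$ for edges from $a\in A$ to $b\notin A$. (To justify the convolution theorem, replace $x^0$ by $x^0-i\varepsilon$ in $W$ and let $\varepsilon\downarrow0$.) Now $W(x)=K_i(x)$ and $W(-x)=K_{-i}(x)$ whenever $x^0\ge0$. Moving a vertex with the largest time into or out of $A$ therefore leaves the product unchanged, so the alternating sum vanishes at every point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:S}]
We group the diagrams in \eqref{e:SN} according to their connected components. On $\{P^0\le E\}$, Lemma~\ref{lem:energy} then gives
\[
\sum_{N\ge0}|g|^N\|S_N\|\le\exp\Bigl(\sum_{N\ge1}\frac{(C|g|)^N}{N!}\sum_{\Gamma\in\CG_N}\frac{\|\Gamma\|}{\Gamma!}\Bigr)\;,
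\]
which is finite for small $|g|$ by Theorem~\ref{theo:main}.

Each $S_N$ commutes with translations. It also commutes with Lorentz transformations, since $\varrho$ and $K_i$ are invariant and invariance is preserved by analytic continuation. The space $\CH_E$ is a countable orthogonal sum of spectral subspaces of $P$, each of which is mapped into $\{P^0\le E\}$ by some Lorentz transformation. The same norm bounds thus hold on $\CH_E$.

It remains to prove unitarity. Consider the vectors with finitely many quanta and with bounded, compactly supported wave functions. They are preserved by the operators $O$ and their adjoints, and on them all integrals below converge absolutely. The adjoint of $O$ is obtained by exchanging incoming with outgoing legs and replacing $\hat\gamma_i$ by $\hat\gamma_{-i}$.

For $N\ge1$, we apply Wick's theorem to $\sum_{n}S_n^*S_{N-n}$. Let $A$ be the set of vertices coming from the left factor, and regard the new contractions as cut edges. Their multiplicities supply the missing part of the factor $1/\Gamma!$. We thus obtain the expression \eqref{e:SN}, with the amplitude of each component $\gamma$ replaced by
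\begin{equation}\label{e:sumA}
\sum_{A\subset\gamma}(-1)^{|A|}\hat\gamma^A\;.
\end{equation}
The only difference from Lemma~\ref{lem:cut} is that this sum is restricted to those $A$ whose pieces are all admissible. For this purpose, a cut edge counts as an incoming leg in $A$ and as an outgoing leg in $A^c$.

If $\gamma$ has no incoming leg, then no piece in $A^c$ is admissible. This forces $A=\gamma$, which is not admissible either, so the sum is empty. The same holds if $\gamma$ has no outgoing leg. Suppose then that $\gamma$ is admissible. An inadmissible piece must touch a cut edge $e$, and all the momenta attached to it flow in the same direction. Its delta function then forces $k_e=0$, where $\varrho$ vanishes. The terms omitted from \eqref{e:sumA} are therefore zero, and the sum vanishes by Lemma~\ref{lem:cut}.

This shows that $S(g)^*S(g)=1$ for real $g$. After decreasing $g_0$ so that $\|S(g)-1\|<1$, the operator $S(g)$ is also invertible, and hence unitary.
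\end{proof}

\begin{remark}
The following heuristic indicates why Dyson's argument does not apply. Vacuum decay involves many quanta, but a state of energy $E$ with $n$ quanta has only about $E/n$ available for each of them. For $U=\phi^4$, the collective coupling of such a state is of order $n\,g\,(E/n)^{2\alpha-d}$, which is small uniformly in $n$ as soon as $2\alpha-d\ge1$. This suggests that $\alpha_d$ is far from optimal, and that convergence could extend to irrational exponents near the canonical one when $d>5$. We have not proved this. Our argument takes absolute values near the complex light cone, and going further would require exploiting the oscillations of the kernel there.
\end{remark}

\end{document}
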